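\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sP}{\mathsf P}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[The Batchelor scale on the unit sphere]{The Batchelor scale and the limiting decay rate\\ on the unit sphere with Rossby-Haurwitz flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Batchelor scale conjecture for a bounded, spatially smooth random flow on the two-dimensional sphere, made of Rossby-Haurwitz flows whose axes and amplitudes are renewed at unit times. For every amplitude range and every diffusivity $\kappa>0$, each non-zero mean-free scalar almost surely decays at an exponential rate between a $\kappa$-independent positive constant and $1+2\kappa$. For large amplitudes we also show that all initial data share one decay rate and one asymptotic profile, and that the rate converges as $\kappa\to0$ to the inviscid mixing rate. This limit tends to $1$ as the amplitude grows, so the universal bound is sharp.
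\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a divergence-free velocity field on the unit sphere $\Sph$ and let $\kappa\ge0$. We study real, mean-free solutions of
\begin{equation}\label{eq:AD}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho,\qquad \rho(0)=\rho_0\in L^2(\Sph).
\end{equation}
Integrals are taken against the normalized area $\sigma$, and $\|\cdot\|$ is the $L^2$ norm. We write $\Pi_\ell$ for the projection onto the space $H_\ell$ of spherical harmonics of degree $\ell$, and we measure mixing by
\[
\|\rho\|_{H^{-1}}^2=\sum_{\ell\ge1}\frac{\|\Pi_\ell\rho\|^2}{\ell(\ell+1)}.
\]
For $\kappa>0$ the energy identity can be written as
\begin{equation}\label{eq:energy}
-\frac1t\log\frac{\|\rho(t)\|}{\|\rho_0\|}=\frac\kappa t\int_0^t\frac{\|\nabla\rho(s)\|^2}{\|\rho(s)\|^2}\dd s .
\end{equation}
We denote by $\underline\lambda$ and $\overline\lambda$ the lower and upper limits of \eqref{eq:energy} as $t\to\infty$.

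A chaotic flow thins the filaments of $\rho$ until diffusion halts the process. Batchelor \cite{Bat} predicted that this happens at a length of order $\sqrt\kappa$. By \eqref{eq:energy}, the prediction amounts to saying that $\underline\lambda$ and $\overline\lambda$ stay away from both $0$ and $\infty$ as $\kappa\to0$. This is the \emph{Batchelor scale conjecture}, in the form studied by Miles and Doering \cite{MD}. The simulations of Pierrehumbert \cite{Pie} suggest more: the rate should have a positive limit as $\kappa\to0$, and the normalized scalar should forget its initial datum and settle on a ``strange eigenmode''.

Bounding $\underline\lambda$ from below is the problem of enhanced dissipation, which is well understood for many random flows. The difficulty lies in bounding $\overline\lambda$ from above. In this work we prove both bounds for an isotropic random flow on $\Sph$, and we establish the two stronger predictions when its amplitude is large.

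\subsection{Construction of the vector field}
For an axis $a\in\Sph$, the zonal Rossby-Haurwitz field of degree two is
\[
u^a(x)=(a\cdot x)(a\times x).
\]
Fix $A>0$. Let $(a_n,\omega_n)_{n\in\mathbb Z}$ be independent and uniformly distributed on $\Sph\times[-A,A]$, and set
\begin{equation}\label{eq:u}
u(t,x)=\omega_nu^{a_n}(x),\qquad t\in[n-1,n).
\end{equation}
Every spatial derivative of $u$ obeys a deterministic bound, and the correlation time is $1$. With $V_a=u^a\cdot\nabla$, the solution operator of one step is the $L^2$ contraction
\[
T_{a,\omega}=\exp(\kappa\Delta-\omega V_a),\qquad T_n:=T_{a_n,\omega_n},
\]
so that $\rho(n)=T_n\cdots T_1\rho_0$. The \emph{dipole moment} of a scalar is
\[
X(\rho)=\sqrt3\int_{\Sph}\rho(x)\,x\dd\sigma(x)\in\mathbb R^3,\qquad |X(\rho)|=\|\Pi_1\rho\|.
\]
Along a solution we put $X_n=X(\rho(n))$ and $Y_n=X_n\cdot a_n$.

\subsection{Main results}
Our first theorem settles the conjecture for the flow \eqref{eq:u}, at every amplitude.

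\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ with the following property. For all $A>0$, all $\kappa>0$ and every non-zero mean-free $\rho_0\in L^2(\Sph)$, almost surely
\[
c\min\{1,A^2\}\le\underline\lambda\le\overline\lambda\le1+2\kappa .
\]
\end{theorem}

Combining this with \eqref{eq:energy} and the inequality $\|\rho\|^2\le\|\rho\|_{H^{-1}}\|\nabla\rho\|$ identifies the size of the filaments.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, almost surely every limit point as $t\to\infty$ of
\[
\frac1t\int_0^t\frac{\|\nabla\rho(s)\|^2}{\|\rho(s)\|^2}\dd s
\]
lies between $c\min\{1,A^2\}/\kappa$ and $(1+2\kappa)/\kappa$. The upper bound also holds for the time averages of $\|\rho\|^2/\|\rho\|_{H^{-1}}^2$.
\end{corollary}

The second theorem describes the vanishing diffusivity limit. It includes the case $\kappa=0$.

\begin{theorem}\label{thm:limit}
There are universal constants $A_0,\kappa_0,\alpha,C>0$ and a deterministic function $\lambda(A,\kappa)$ on $[A_0,\infty)\times[0,\kappa_0]$ such that the following hold.
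\begin{enumerate}[label=(\roman*)]
\item For every non-zero mean-free $\rho_0\in L^2(\Sph)$, almost surely
\[
\lim_{t\to\infty}-\frac1t\log\|\rho(t)\|_{H^{-1}}=\lambda(A,\kappa).
\]
If $\kappa>0$, then also $\underline\lambda=\overline\lambda=\lambda(A,\kappa)$.
\item The map $\kappa\mapsto\lambda(A,\kappa)$ is continuous on $[0,\kappa_0]$. In particular, the $L^2$ decay rate converges as $\kappa\to0$ to the inviscid mixing rate $\lambda(A,0)$.
\item $0\le 1+2\kappa-\lambda(A,\kappa)\le C(A^{-1}+\kappa)^\alpha$.
\item There is a stationary sequence of random distributions $\Theta_n\in H^{-1}(\Sph)$, which does not depend on $\rho_0$, such that almost surely
\[
\limsup_{n\to\infty}\frac1n\log\Big\|\frac{\rho(n)}{Y_n}-\Theta_n\Big\|_{H^{-1}}\le-\alpha .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We comment on the scope of these statements.
\begin{enumerate}[label=(\roman*)]
\item The bound $\overline\lambda\le1+2\kappa$ does not involve the amplitude. If $X(\rho_0)\neq0$, it remains true when each step is replaced by any smooth, time-dependent zonal flow about $a_n$, even one chosen with knowledge of $a_n$ and of the scalar. By Theorem~\ref{thm:limit}(iii), the constant $1$ cannot be lowered.
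\item That bound is a case of Theorem~\ref{thm:integral}, which is valid on closed manifolds of any dimension. On a surface, it applies to every renewing flow whose stream function is a Gaussian random element of a Laplace eigenspace.
\item The exceptional null sets may depend on $A$, $\kappa$ and $\rho_0$.
\item The randomness of the axes is essential to our proof, which does not cover alternation between two fixed axes. We also do not know whether the decay rate converges as $\kappa\to0$ when $A<A_0$.
\end{enumerate}
\end{remark}

\subsection{Context and contributions}
Almost sure exponential mixing that is uniform in $\kappa$, and hence a positive lower bound on $\underline\lambda$, was obtained for stochastic Navier-Stokes flows in \cite{BBP}. For alternating random shears on the torus it was obtained in \cite{CIS}, building on \cite{BCG}. On the sphere, Del Zotto and Nualart \cite{DN} proved it for the fields $u^a$ with two fixed axes and random amplitudes.

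Upper bounds on $\overline\lambda$ are much scarcer. They must use the structure of the flow, because some bounded velocity fields produce superexponential decay \cite{Row1}. For stochastic Navier-Stokes flows, Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY} gave a finite bound that diverges as $\kappa\to0$. Chemnitz and Chemnitz \cite{CC} found the first $\kappa$-independent bound for a white-in-time flow with four modes. Stacy \cite{Sta} extended it to arbitrary finite sets of white-in-time modes on $\mathbb T^2$. These two works are the closest to ours. Both apply It\^o's formula to the logarithm of a low-mode projection, so they rely on the absence of time correlations and on a velocity that is unbounded. The limit of the decay rate as $\kappa\to0$ has been studied formally and numerically, for instance in \cite{HV}.

To the best of our knowledge, the literature contains no proof of the conjecture for a bounded, time-correlated mixing flow, and no proof that an almost sure decay rate converges to the inviscid mixing rate. The argument has three parts.
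\begin{enumerate}[label=(\roman*)]
\item \emph{A random first integral.} During the $n$-th step, the component of the dipole moment along $a_n$ is only affected by diffusion. High modes can cancel the other components, but not this one. Since $a_n$ is independent of the past, the mean logarithmic loss per step is at most $1+2\kappa$. The idea of following a low-mode projection comes from \cite{CC}, and the skew-symmetry noted in \cite{Sta} is an infinitesimal counterpart of our conservation law. Rowan \cite{Row2} propagated the expected logarithm of a few modes in the dynamo problem, by a different mechanism.
\item \emph{An averaged estimate that is uniform in frequency and diffusivity.} Isotropy closes the evolution of the mean energy spectrum. We show that the non-zonal part of $T_{a,\omega}$ contributes little to it. The proof uses a Feynman-Kac formula with an oscillatory phase, as in the study of shear flows in \cite{LL}.
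\item \emph{Contraction of directions.} Areas spanned by two solutions decay strictly faster than the square of the lower bound in (i). We can then follow the classical projective method for products of random matrices \cite{BL} in infinite dimensions, with estimates uniform in $\kappa$.
\end{enumerate}

\subsection*{Organization of the paper}
Section~\ref{sec:integral} contains the upper bound on $\overline\lambda$. Section~\ref{sec:spectrum} analyses the mean energy spectrum, and Section~\ref{sec:mixing} completes the proof of Theorem~\ref{thm:main}. We study the projective process in Section~\ref{sec:proj} and prove Theorem~\ref{thm:limit} in Section~\ref{sec:limit}.

\section{Random first integrals}\label{sec:integral}

\subsection{An abstract criterion}
Let $\mathrm M$ be a closed Riemannian manifold. Let $E\subset L^2(\mathrm M)$ be a real eigenspace of $-\Delta$, with eigenvalue $\Lambda>0$ and orthogonal projection $\Pi_E$.

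\begin{theorem}\label{thm:integral}
Let $(\mathcal F_n)$ be a filtration. Let $\psi_n\in E$ be an $\mathcal F_n$-measurable unit vector, independent of $\mathcal F_{n-1}$, whose law $\nu$ satisfies
\[
\sup_{\xi\in E,\ \|\xi\|=1}\int\log^2|\langle\xi,\psi\rangle|\dd\nu(\psi)<\infty,
\]
and set
\[
\gamma=\sup_{\xi\in E,\ \|\xi\|=1}\int-\log|\langle\xi,\psi\rangle|\dd\nu(\psi).
\]
Assume that on $[n-1,n)$ the velocity $u$ is $\mathcal F_n$-measurable, bounded in $C^1(\mathrm M)$ and divergence-free, and that $u\cdot\nabla\psi_n=0$. If $\kappa\ge0$ and $\Pi_E\rho_0\ne0$, then almost surely $\Pi_E\rho(n)\neq0$ for all $n$ and
\[
\liminf_{n\to\infty}\frac1n\log\|\Pi_E\rho(n)\|\ge-\gamma-\kappa\Lambda .
\]
\end{theorem}

\begin{proof}
Testing the equation against $\psi_n$ on $[n-1,n)$ gives
\[
\frac{\mathrm d}{\mathrm dt}\langle\rho,\psi_n\rangle=\langle\rho,u\cdot\nabla\psi_n\rangle+\kappa\langle\rho,\Delta\psi_n\rangle=-\kappa\Lambda\langle\rho,\psi_n\rangle .
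\]
Suppose that $\Pi_E\rho(n-1)\ne0$, and let $\tau_n=|\langle\rho(n-1),\psi_n\rangle|/\|\Pi_E\rho(n-1)\|$. Then
\begin{equation}\label{eq:step}
\|\Pi_E\rho(n)\|\ge|\langle\rho(n),\psi_n\rangle|=e^{-\kappa\Lambda}\tau_n\|\Pi_E\rho(n-1)\|.
\end{equation}
Given $\mathcal F_{n-1}$, the variable $-\log\tau_n$ has mean at most $\gamma$ and a uniformly bounded second moment. In particular $\tau_n>0$ almost surely, so the recursion never stops. The strong law for martingales with bounded increments in $L^2$ gives $\limsup\frac1n\sum_{i\le n}(-\log\tau_i)\le\gamma$, and \eqref{eq:step} concludes the proof.
\end{proof}

\subsection{The dipole moment}
We return to the flow \eqref{eq:u} and take $E=H_1$, $\Lambda=2$ and $\psi_n=\sqrt3\,a_n\cdot x$. If $\xi\in\mathbb R^3$ is a unit vector, then $\xi\cdot a_n$ is uniform on $[-1,1]$. Hence $\gamma=1$. Moreover, whenever $X_0\neq0$, the variables
\[
\tau_n=\frac{|X_{n-1}\cdot a_n|}{|X_{n-1}|}
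\]
are independent and uniform on $[0,1]$. In this notation \eqref{eq:step} reads
\begin{equation}\label{eq:Y}
|Y_n|=e^{-2\kappa}\tau_n|X_{n-1}|,\qquad\text{so that}\qquad |Y_n|\ge e^{-2\kappa n}\tau_1\cdots\tau_n|X_0|.
\end{equation}

The next lemma removes the assumption $X_0\neq0$. Let $Y_{\ell m}$, $|m|\le\ell$, be the standard orthonormal basis of the complexification of $H_\ell$.

\begin{lemma}\label{lem:generate}
Let $A>0$ and $\kappa\geq0$. For each non-zero mean-free $\rho_0$ there is a deterministic $n_0$ such that $X_{n_0}\ne0$ almost surely.
\end{lemma}

\begin{proof}
Let $\ell$ be the lowest degree present in $\rho_0$, and suppose $\ell\ge2$. It suffices to show that $\Pi_{\ell-1}T_{a,\omega}\rho_0\neq0$ for almost every $(a,\omega)$. Indeed, the lowest degree then drops at each step until it equals $1$, where it stays by \eqref{eq:Y}.

The map $(a,\omega)\mapsto\Pi_{\ell-1}T_{a,\omega}\rho_0$ is real-analytic on $\Sph\times\mathbb R$. For $\kappa=0$ this holds because the flow map is the rotation about $a$ by the angle $\omega\,a\cdot x$. For $\kappa>0$, the bound $\|V_ae^{\kappa s\Delta}\|\le C(\kappa s)^{-1/2}$ makes the Duhamel series converge locally uniformly in complex $(a,\omega)$. So we only need to show that the map is not identically zero.

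The operator $V_a$ is a generator of rotations followed by multiplication by $a\cdot x$. It therefore sends $H_k$ into $H_{k-1}\oplus H_{k+1}$, and
\[
\partial_\omega\big|_{\omega=0}\Pi_{\ell-1}T_{a,\omega}\rho_0=-\Big(\int_0^1e^{-\kappa\ell(\ell-1)(1-s)-\kappa\ell(\ell+1)s}\dd s\Big)\Pi_{\ell-1}V_a\Pi_\ell\rho_0 .
\]
The common kernel in $H_\ell$ of the operators $\Pi_{\ell-1}V_a$, $a\in\Sph$, is invariant under rotations. It is a proper subspace, since $V_{e_3}Y_{\ell1}=ix_3Y_{\ell1}$ has a non-zero component along $Y_{\ell-1,1}$. As $H_\ell$ is irreducible, this kernel is trivial. Thus the derivative is non-zero for some $a$.
\end{proof}

\section{The mean energy spectrum}\label{sec:spectrum}

\subsection{Isotropy}
Let $Z_a$ be the average over rotations about $a$, followed by $e^{\kappa\Delta}$. Set $N_{a,\omega}=T_{a,\omega}-Z_a$. For $a=e_3$ we drop the axis from the notation, and we call the closed span of $\{Y_{\ell m}\}_\ell$ the \emph{sector} $m$. The operator $T_\omega$ preserves each sector. It equals $Z$ on the sector $0$ and $N_\omega$ on all the others.

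For a non-negative sequence $w=(w_\ell)_{\ell\ge1}$, put $\|\rho\|_w^2=\sum_\ell w_\ell\|\Pi_\ell\rho\|^2$. For $B\in\{T,Z,N\}$, define
\[
q^B(\ell,k)=\EE\|\Pi_kB_\omega\Pi_\ell\|_{\HS}^2,\qquad(\sP^Bw)_\ell=\frac1{2\ell+1}\sum_{k\ge1}q^B(\ell,k)w_k .
\]
We regard $\sP^B$ as an operator on the sequence space with inner product $\langle f,g\rangle_\mu=\sum_{\ell\geq1}(2\ell+1)f_\ell g_\ell$.

\begin{lemma}\label{lem:schur}
For deterministic mean-free $\rho$ and $w\ge0$,
\[
\EE\|B_{a,\omega}\rho\|_w^2=\|\rho\|_{\sP^Bw}^2 .
\]
The operator $\sP^T$ is self-adjoint and $\sP^T=\sP^Z+\sP^N$. The operator $\sP^Z$ is diagonal, with entries $e^{-2\kappa\ell(\ell+1)}/(2\ell+1)$.
\end{lemma}

\begin{proof}
The operator $B_{a,\omega}$ has the law of $B_\omega$ conjugated by a Haar-distributed rotation. Hence $\EE[B_{a,\omega}^*\Pi_kB_{a,\omega}]$ commutes with rotations. By Schur's lemma it is a scalar on each $H_\ell$, and taking traces shows that the scalar is $q^B(\ell,k)/(2\ell+1)$. This gives the identity.

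Since $T_\omega^*=T_{-\omega}$ and $\omega$ is symmetric, $q^T$ is a symmetric matrix. The last two claims follow by summing the squared Hilbert-Schmidt norms over sectors.
\end{proof}

\subsection{The non-zonal part}
We first show that a function in a sector $m\ne0$ is unlikely to end the step at degrees comparable to $|m|$.

\begin{lemma}\label{lem:sector}
Let $m\neq0$, $0<\delta\le1$ and $\kappa\ge0$. For every $h$ in the sector $m$ with $\|h\|=1$,
\[
\EE\sum_{|m|\le k\le|m|/\delta}|\langle T_\omega h,Y_{km}\rangle|^2\le\frac{2\pi}{A\delta^2}+2\kappa .
\]
\end{lemma}

\begin{proof}
Put $L=|m|/\delta$, and let $\mathcal H$ be the span of the $Y_{km}$ with $k\le L$.

\emph{Step 1: a pointwise bound.} In polar coordinates, an element $g=f(\vartheta)e^{im\varphi}$ of $\mathcal H$ has $f(0)=f(\pi)=0$. Therefore
\[
\|\nabla g\|^2=\frac12\int_0^\pi\Big(|f'|^2+\frac{m^2|f|^2}{\sin^2\vartheta}\Big)\sin\vartheta\dd\vartheta\ge|m|\int_0^\pi|f||f'|\dd\vartheta\ge|m|\sup|f|^2 .
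\]
Also $\|\nabla g\|^2\le2L^2\|g\|^2$. Maximizing $|g(x)|^2$ over unit vectors $g\in\mathcal H$ yields
\begin{equation}\label{eq:christoffel}
\sum_{|m|\le k\le L}|Y_{km}(x)|^2\le\frac{2L^2}{|m|},\qquad x\in\Sph .
\end{equation}

\emph{Step 2: the stochastic representation.} On the sector $m$, the generator of $T_\omega$ is $\kappa\Delta-im\omega x_3$. Let $R_s$ be a Brownian motion on $SO(3)$, independent of $\omega$ and started at the identity, normalized so that $R_sx$ has generator $\kappa\Delta$. The Feynman-Kac formula gives
\[
T_\omega h(x)=\EE_R\big[e^{-im\omega\,v\cdot x}h(R_1x)\big],\qquad v=\int_0^1R_s^{\mathsf T}e_3\dd s .
\]
We have $v\cdot e_3\le1$ and $\EE_R[v\cdot e_3]=\int_0^1e^{-2\kappa s}\dd s\ge1-\kappa$. By Markov's inequality, $\PP(|v|<1/2)\le2\kappa$.

By Jensen's inequality, the quantity to be estimated is at most the expectation of
\[
S=\sum_{|m|\le k\le L}\Big|\int_{\Sph} e^{-im\omega\,v\cdot x}h(R_1x)\overline{Y_{km}(x)}\dd\sigma\Big|^2 .
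\]
Bessel's inequality gives $S\le1$, so the event $\{|v|<1/2\}$ contributes at most $2\kappa$.

\emph{Step 3: averaging over the amplitude.} Fix a path $R$ with $|v|\ge1/2$. The height $v\cdot x/|v|$ is uniform on $[-1,1]$ under $\sigma$. Plancherel's theorem in this variable shows that, for $G\in L^2(\Sph)$,
\[
\frac1{2A}\int_{\mathbb R}\Big|\int_{\Sph} e^{-im\omega\,v\cdot x}G\dd\sigma\Big|^2\dd\omega\le\frac{\pi\|G\|^2}{2A|m||v|}\le\frac{\pi\|G\|^2}{A|m|}.
\]
Take $G=(h\circ R_1)\overline{Y_{km}}$, sum over $k$ and use \eqref{eq:christoffel}. The average of $S$ over $\omega$ is then at most $2\pi L^2/(Am^2)=2\pi/(A\delta^2)$.
\end{proof}

\begin{proposition}\label{prop:N}
For $A\ge1$ and $\kappa\geq 0$,
\[
\|\sP^N\|\le\eps(A,\kappa):=4A^{-1/6}+2\sqrt\kappa .
\]
Consequently $\|\sP^T\|\le\frac13+\eps(A,\kappa)$.
\end{proposition}

\begin{proof}
For $m\neq0$ and $\ell,k\ge|m|$, let $c_m(\ell,k)=\EE|\langle T_\omega Y_{\ell m},Y_{km}\rangle|^2$. Since $T_\omega$ is a contraction, all row and column sums of $c_m$ are at most $1$. For $f,g\ge0$,
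\[
\langle f,\sP^Ng\rangle_\mu=\sum_{m\ne0}\sum_{\ell,k}c_m(\ell,k)f_\ell g_k .
\]
We split the sum according to whether $|m|<\delta k$ or not.

For each $k$, at most $2\delta k$ non-zero values of $m$ satisfy $|m|<\delta k$. By the Cauchy-Schwarz inequality, these terms contribute at most
\[
\Big(\sum_{\ell}(2\ell+1)f_\ell^2\Big)^{1/2}\Big(\sum_k2\delta k\,g_k^2\Big)^{1/2}\le\sqrt\delta\,\|f\|_\mu\|g\|_\mu .
\]
In the remaining terms $k\le|m|/\delta$, and Lemma~\ref{lem:sector} bounds the row sums. The Cauchy-Schwarz inequality shows that they contribute at most $(2\pi A^{-1}\delta^{-2}+2\kappa)^{1/2}\|f\|_\mu\|g\|_\mu$. Choosing $\delta=A^{-1/3}$ gives the first claim. The second follows from Lemma~\ref{lem:schur}.
\end{proof}

\section{Uniform-in-$\kappa$ decay and proof of Theorem~\ref{thm:main}}\label{sec:mixing}

We start with two deterministic estimates. A solution $g$ of \eqref{eq:AD} with velocity $\pm\omega u^a$, $|\omega|\le A$, satisfies $\frac{\mathrm d}{\mathrm dt}\|\nabla g\|\le CA\|\nabla g\|$. It also satisfies $2\kappa\int_0^1\|\nabla g\|^2\dd t\le\|g(0)\|^2$. By duality, for integers $n\geq0$ and $n\le s\le t\le n+1$,
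\begin{equation}\label{eq:smooth}
\|\rho(t)\|_{H^{-1}}\le e^{CA}\|\rho(s)\|_{H^{-1}},\qquad\|\rho(n+1)\|\le e^{CA}\kappa^{-1/2}\|\rho(n)\|_{H^{-1}} .
\end{equation}
The second inequality requires $\kappa>0$. Thus exponential rates can be computed along integer times, and for $\kappa>0$ they are the same in $L^2$ and in $H^{-1}$.

Fix universal constants $A_1\geq1$ and $\kappa_1>0$ with $\eps(A_1,\kappa_1)\le1/6$. The next result passes from large amplitudes to all amplitudes.

\begin{proposition}\label{prop:gap}
Let $A>0$, $j=\lceil A_1/A\rceil$ and $0\le\kappa\le\kappa_1/j$. Then $\|\sP^T\|\le1-1/(8j^2)$.
\end{proposition}

\begin{proof}
Let $f\ge0$ with $\|f\|_\mu=1$, and set $F=\sum_\ell f_\ell\Pi_\ell$, so that $\|F\|_{\HS}=1$. The map $\Phi_\omega(F)=T_\omega FT_\omega^*$ is a contraction for the Hilbert-Schmidt norm, and
\[
\langle f,\sP^Tf\rangle_\mu=\EE\langle F,\Phi_\omega F\rangle_{\HS}.
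\]
Denote this number by $1-d$. Then $\EE\|\Phi_\omega F-F\|_{\HS}^2\le2d$, and telescoping gives $\EE\|\Phi^j_\omega F-F\|_{\HS}\le j\sqrt{2d}$.

Now $T_\omega^j=\exp(j\kappa\Delta-j\omega V_{e_3})$ is one step of the model with parameters $(jA,j\kappa)$. Proposition~\ref{prop:N} therefore gives
\[
\tfrac12\ge\EE\langle F,\Phi_\omega^jF\rangle_{\HS}\ge1-j\sqrt{2d},
\]
that is, $d\ge1/(8j^2)$. This bounds the norm, because $\sP^T$ is self-adjoint with non-negative entries.
\end{proof}

From now on we let $w^0_\ell=(2\ell+1)^{-2}$. Note that
\begin{equation}\label{eq:w0}
\|w^0\|_\mu\le\tfrac12,\qquad\|\rho\|_{H^{-1}}\le3\|\rho\|_{w^0},\qquad\sup_\ell|f_\ell|\le\|f\|_\mu .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:generate}, we may apply Theorem~\ref{thm:integral} from time $n_0$, conditionally on the first $n_0$ steps. Since $\|\rho(t)\|\ge|X_n|$ for $t\le n$, we obtain $\overline\lambda\le1+2\kappa$.

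Let $j=\lceil A_1/A\rceil$. If $\kappa>\kappa_1/j$, the Poincar\'e inequality and \eqref{eq:energy} give $\underline\lambda\ge2\kappa_1/j$. Otherwise, Lemma~\ref{lem:schur}, Proposition~\ref{prop:gap} and \eqref{eq:w0} give
\[
\EE\|\rho(n)\|_{H^{-1}}^2\le9\|\rho_0\|^2_{(\sP^T)^nw^0}\le9\Big(1-\frac1{8j^2}\Big)^n\|\rho_0\|^2 .
\]
The Borel-Cantelli lemma and \eqref{eq:smooth} then yield $\underline\lambda\ge1/(16j^2)$. In both cases $\underline\lambda\ge c\min\{1,A^2\}$.
\end{proof}

\section{The projective process}\label{sec:proj}

In this section $A\geq1$ and $\eps=\eps(A,\kappa)\le1/3$. All constants are universal.

\subsection{An adapted norm}
Define
\[
w=\sum_{i\ge0}(2\eps)^{-i}(\sP^N)^iw^0,\qquad\|\cdot\|_*=\|\cdot\|_w .
\]
By Proposition~\ref{prop:N} and \eqref{eq:w0}, we have $w^0\le w\le1$ and $\sP^Nw\le2\eps w$. Consequently
\begin{equation}\label{eq:compare}
\max\{|X(\rho)|,\|\rho\|_{H^{-1}}\}\le3\|\rho\|_*\le3\|\rho\| .
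\end{equation}
For deterministic $\rho$, Lemma~\ref{lem:schur} gives
\begin{equation}\label{eq:star}
\EE\|N_{a,\omega}\rho\|_*^2\le2\eps\|\rho\|_*^2,\qquad\EE\|Z_a\rho\|_*^2\le\|\rho\|_*^2,\qquad\EE\|T_{a,\omega}\rho\|_*^2\le\|\rho\|_*^2 .
\end{equation}
We write $\|\rho\wedge\rho'\|_*$ for the area of the parallelogram spanned by $\rho$ and $\rho'$, computed in the Hilbert norm $\|\cdot\|_*$.

\subsection{Decay of areas}
We need a numerical fact about the Legendre polynomials $P_\ell$.

\begin{lemma}\label{lem:legendre}
Let $\zeta$ be uniform on $[-1,1]$. There is $s\in(0,0.02]$ such that
\[
\EE|\zeta|^s\le e^{-0.99s},\qquad\EE|P_2(\zeta)|^s\le e^{-1.09s},\qquad\EE|P_3(\zeta)|^s\le e^{-1.09s}.
\]
\end{lemma}

\begin{proof}
The first bound holds for all $s\le0.02$, since $\EE|\zeta|^s=1/(1+s)$. For $0\le b<1$,
\[
\EE\log|\zeta^2-b^2|=(1+b)\log(1+b)+(1-b)\log(1-b)-2=\sum_{i\ge1}\frac{b^{2i}}{i(2i-1)}-2\le1.4\,b^2-2 ,
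\]
because the coefficients of the series sum to $2\log2$. Recall that $P_2=\frac32(\zeta^2-\frac13)$ and $P_3=\frac52\zeta(\zeta^2-\frac35)$. Hence $\EE\log|P_2|<-1.1$ and $\EE\log|P_3|<-1.2$. Finally, $s^{-1}\log\EE|P_\ell|^s\to\EE\log|P_\ell|$ as $s\to0$.
\end{proof}

We fix such an $s$ and set $p=s/2$.

\begin{proposition}\label{prop:area}
There is $\eps_0\in(0,1/3]$ such that, if $\eps\le\eps_0$, any two solutions with deterministic data satisfy
\[
\EE\|\rho(n)\wedge\rho'(n)\|_*^p\le Ce^{-2.06pn}\|\rho_0\wedge\rho_0'\|_*^p,\qquad n\geq0 .
\]
\end{proposition}

\begin{proof}
Fix an integer $j$ with $8e^{-2.08p(j-1)}\le e^{-2.06pj}$. Set $\mathbf T=T_j\cdots T_1$ and $\mathbf Z=Z_{a_j}\cdots Z_{a_1}$, and let $\|\rho\|_*=1$. We have
\[
\mathbf T-\mathbf Z=\sum_{i=1}^jT_j\cdots T_{i+1}N_{a_i,\omega_i}Z_{a_{i-1}}\cdots Z_{a_1},
\]
so \eqref{eq:star} gives $\EE\|(\mathbf T-\mathbf Z)\rho\|_*^2\le2\eps j^2$.

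On $H_\ell$, the operator $Z_a$ is $e^{-\kappa\ell(\ell+1)}$ times the projection onto the unit vector $\sqrt{2\ell+1}\,P_\ell(a\cdot x)$. By the addition theorem, the unit vectors attached to $a$ and $a'$ have inner product $P_\ell(a\cdot a')$. Thus $\mathbf Z\Pi_\ell$ has rank at most one, and
\[
\|\mathbf Z\Pi_\ell\rho\|_*\le\prod_{i=1}^{j-1}|P_\ell(a_i\cdot a_{i+1})| .
\]
The variables $a_i\cdot a_{i+1}$ are independent and uniform on $[-1,1]$. We use this bound for $\ell\le3$. For the higher degrees, Lemma~\ref{lem:schur} gives $\EE\|\mathbf Z\sum_{\ell\ge4}\Pi_\ell\rho\|_*^2\le9^{-j}$, and we note that $\log3>1.09$.

Write $\mathbf T\rho=\mathbf Z\Pi_1\rho+r$. Lemma~\ref{lem:legendre} and the subadditivity of $x\mapsto x^s$ give
\[
\EE\|\mathbf Z\Pi_1\rho\|_*^s\le e^{-0.99s(j-1)},\qquad\EE\|r\|_*^s\le3e^{-1.09s(j-1)}+(2\eps j^2)^{s/2}\le4e^{-1.09s(j-1)},
\]
provided that $\eps\le\eps_0$ and $\eps_0$ is small enough.

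Now let $\rho,\rho'$ be orthonormal for $\|\cdot\|_*$. Since $\mathbf Z\Pi_1$ has rank at most one,
\[
\mathbf T\rho\wedge\mathbf T\rho'=\mathbf Z\Pi_1\rho\wedge r'+r\wedge\mathbf Z\Pi_1\rho'+r\wedge r' .
\]
The Cauchy-Schwarz inequality then yields
\[
\EE\|\mathbf T\rho\wedge\mathbf T\rho'\|_*^p\le4e^{-1.04s(j-1)}+4e^{-1.09s(j-1)}\le8e^{-2.08p(j-1)}\le e^{-2.06pj}.
\]
Every decomposable bivector is a multiple of $\rho\wedge\rho'$ for some orthonormal pair. We may therefore iterate this estimate over independent blocks of $j$ steps. By \eqref{eq:star}, each of the fewer than $j$ remaining steps contributes a factor of at most $1$.
\end{proof}

\subsection{The stationary profile}
Choose $A_0\geq1$ and $0<\kappa_0\le0.005$ with $\eps(A_0,\kappa_0)\le\eps_0$. From now on $A\ge A_0$ and $0\le\kappa\le\kappa_0$. Set $q=p/3$ and $\beta=0.02q$.

\begin{proposition}\label{prop:contract}
If $X(\rho_0)\neq0$ and $X(\rho_0')\ne0$, then for $n\ge1$
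\[
\EE\Big\|\frac{\rho(n)}{Y_n}-\frac{\rho'(n)}{Y'_n}\Big\|_*^q\le Ce^{-\beta n}\Big(\frac{\|\rho_0\|\,\|\rho_0'\|}{|X(\rho_0)|\,|X(\rho_0')|}\Big)^q .
\]
\end{proposition}

\begin{proof}
Since $p\le0.01$ and $\kappa\le0.005$, the bound \eqref{eq:Y} implies
\[
\EE|Y_n|^{-p}\le\Big(\frac{e^{2\kappa p}}{1-p}\Big)^n|X(\rho_0)|^{-p}\le e^{1.02pn}|X(\rho_0)|^{-p},
\]
and likewise for $Y_n'$.

The vector $Y_n'\rho(n)-Y_n\rho'(n)$ is the contraction of $\rho(n)\wedge\rho'(n)$ with the functional $\rho\mapsto X(\rho)\cdot a_n$. By \eqref{eq:compare}, this functional has norm at most $3$. Hence
\[
\Big\|\frac{\rho(n)}{Y_n}-\frac{\rho'(n)}{Y'_n}\Big\|_*\le\frac{3\|\rho(n)\wedge\rho'(n)\|_*}{|Y_n|\,|Y_n'|}.
\]
Apply H\"older's inequality with three equal exponents and use Proposition~\ref{prop:area}. The resulting exponent is $(-2.06+2\cdot1.02)qn=-\beta n$.
\end{proof}

Let $\phi=\sqrt3\,x_3$. For $n\in\mathbb Z$ and $k\ge1$, let $\Theta_n^{(k)}$ be the multiple of $T_nT_{n-1}\cdots T_{n-k+1}\phi$ normalized by
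\[
X(\Theta_n^{(k)})\cdot a_n=1 .
\]
It is almost surely well defined, by \eqref{eq:Y}. The same formula shows that $\EE\|\Theta_n^{(1)}\|_*^q\le C$ and $\EE|X(T_{n-k}\phi)|^{-q}\le C$.

Apply Proposition~\ref{prop:contract} to the data $\phi$ and $T_{n-k}\phi$ at time $n-k$, conditionally on the step $n-k$. We get $\EE\|\Theta_n^{(k+1)}-\Theta_n^{(k)}\|_*^q\le Ce^{-\beta k}$. Summing this series and using \eqref{eq:compare}, we find that $\Theta_n^{(k)}$ converges almost surely in $H^{-1}$ to a limit $\Theta_n$, with
\begin{equation}\label{eq:Theta}
\sup_k\EE\|\Theta_n^{(k)}\|_*^q\le C,\qquad\EE\|\Theta_n\|_{H^{-1}}^q\le C,\qquad\EE\|\Theta_n-\Theta_n^{(k)}\|_{H^{-1}}^q\le Ce^{-\beta k}.
\end{equation}
The sequence $(\Theta_n)$ is stationary and ergodic, since it is a factor of an i.i.d.\ sequence. The normalization implies $|X(\Theta_n)|\ge1$.

\section{The vanishing diffusivity limit}\label{sec:limit}

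We will show that the decay rate is
\begin{equation}\label{eq:formula}
\lambda(A,\kappa):=1+2\kappa-\EE\log|X(\Theta_0)| .
\end{equation}
We repeatedly use the elementary inequality
\begin{equation}\label{eq:log}
\big|\log|\xi|-\log|\xi'|\big|\le\log(1+|\xi-\xi'|)\le q^{-1}|\xi-\xi'|^q,\qquad|\xi|,|\xi'|\ge1,
\end{equation}
together with $|X(\rho)|\le\sqrt2\|\rho\|_{H^{-1}}$. By \eqref{eq:Theta}, the expectation in \eqref{eq:formula} is finite.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
\emph{Proof of (iv).} By Lemma~\ref{lem:generate}, after conditioning on finitely many steps and shifting time, we may assume that $X_0\ne0$. The normalized solution issued from $\phi$ at time $0$ is $\Theta_n^{(n)}$. Proposition~\ref{prop:contract} and \eqref{eq:Theta} therefore give
\[
\EE\Big\|\frac{\rho(n)}{Y_n}-\Theta_n\Big\|_{H^{-1}}^q\le C(\rho_0)e^{-\beta n}.
\]
The Borel-Cantelli lemma proves (iv) for any $\alpha\le\beta/q$.

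\emph{Proof of (i).} By \eqref{eq:Y},
\[
\log|Y_{n+1}|-\log|Y_n|=-2\kappa+\log\tau_{n+1}+\log\Big|X\Big(\frac{\rho(n)}{Y_n}\Big)\Big| .
\]
By (iv) and \eqref{eq:log}, replacing the last term with $\log|X(\Theta_n)|$ makes an almost surely summable error. The strong law for $(\log\tau_n)$ and the ergodic theorem for $(\Theta_n)$ then show that
\[
\frac1n\log|Y_n|\to-\lambda(A,\kappa).
\]
The ratio $\|\rho(n)\|_{H^{-1}}/|Y_n|$ is at least $1/\sqrt2$. By (iv), it is at most $\|\Theta_n\|_{H^{-1}}+o(1)$, which grows subexponentially by \eqref{eq:Theta} and the Borel-Cantelli lemma. So $\|\rho(n)\|_{H^{-1}}$ has the same exponential rate as $|Y_n|$. The estimates \eqref{eq:smooth} extend this to continuous time, and to the $L^2$ norm when $\kappa>0$.

\emph{Proof of (ii).} Let $G_k(\kappa)=\EE\log|X(\Theta_0^{(k)})|$. By \eqref{eq:Theta} and \eqref{eq:log}, $G_k$ converges to $\EE\log|X(\Theta_0)|$ uniformly for $\kappa\in[0,\kappa_0]$. It is thus enough to show that each $G_k$ is continuous.

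The operator $T_{a,\omega}$ is strongly continuous on $L^2$ as a function of $\kappa\ge0$. This follows from the energy estimate for smooth data, and extends to all data by density. At each fixed $\kappa$, the normalizing factor in $\Theta_0^{(k)}$ is almost surely non-zero. Hence $\log|X(\Theta_0^{(k)})|$ is continuous in probability as a function of $\kappa$. These variables are non-negative, and \eqref{eq:Theta} bounds their exponential moment of order $q$ uniformly in $\kappa$. They are therefore uniformly integrable, and $G_k$ is continuous.

\emph{Proof of (iii).} The lower bound follows from \eqref{eq:formula} and $|X(\Theta_0)|\ge1$. For the upper bound, let $\Theta'=\Theta_{-1}^{(k)}$, which is independent of $(a_0,\omega_0)$. Then $\Theta_0^{(k+1)}=T_0\Theta'/Y$, where $Y=X(T_0\Theta')\cdot a_0$. By \eqref{eq:Y} and $|X(\Theta')|\ge1$, we have $|Y|\ge e^{-2\kappa}\tau$, where $\tau$ is uniform on $[0,1]$ given $\Theta'$.

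The dipole moment of $Z_{a_0}\Theta'$ is $Ya_0$. Consequently
\[
X(\Theta_0^{(k+1)})-a_0=\frac{X(N_{a_0,\omega_0}\Theta')}{Y}.
\]
We apply the Cauchy-Schwarz inequality conditionally on $\Theta'$, and then use \eqref{eq:compare}, \eqref{eq:star} and \eqref{eq:Theta}:
\[
\EE\big|X(\Theta_0^{(k+1)})-a_0\big|^q\le C\,(\EE\tau^{-2q})^{1/2}(2\eps)^{q/2}\,\EE\|\Theta'\|_*^q\le C\eps^{q/2}.
\]
By \eqref{eq:log} with $\xi'=a_0$, this gives $G_{k+1}(\kappa)\le C\eps^{q/2}$. Letting $k\to\infty$ and recalling that $\eps=4A^{-1/6}+2\sqrt\kappa$, we obtain (iii) with $\alpha=q/12$. This value is smaller than $\beta/q$, so it also serves in (iv).
\end{proof}

\end{document}
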